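# FAST LIKELIHOOD SEARCH AND BAYESIAN SAMPLING OF PHYLOGENIES FROM SEQUENCES OF LOGARITHMIC LENGTH

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Below the Ising model phase transition, specially designed algorithms recover a phylogeny on $n$ taxa from $O(\log n)$ sites. The methods in common use work differently: they rearrange a tree repeatedly under the guidance of its likelihood. We show that this approach also succeeds, in polynomial time, from $O(\log n)$ sites. With high probability, every incorrect tree can be given a much higher likelihood by replacing a bounded number of its edges. Consequently local search finds the true tree from any start. The nearest-neighbor interchange Metropolis chain for the posterior mixes in polynomial time on sequences of length $\Theta(\log n)$, and its Metropolis-coupled version does so on all longer sequences.

For discretized edge lengths these results hold all the way to the phase transition, and they extend to every reversible model below its Kesten–Stigum bound. For sufficiently short edges of comparable length they hold without discretization.

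## 1. Introduction

A phylogeny on $n$ taxa is inferred from $N$ aligned sites, each of which has evolved independently along the same unknown tree. Any method needs $N=\Omega(\log n)$ [6]. Under the Cavender–Farris–Neyman (CFN) model this order suffices when all edges are shorter than $\lambda_0=\log(2)/4$, the phase transition for ancestral reconstruction. This was proved by Mossel [13] for balanced trees and by Daskalakis, Mossel and Roch [5] for general trees with discretized edge lengths. Mihaescu, Hill and Rao [12] gave an $O(n^3)$ algorithm without discretization, and Roch [16] treated reversible models. Above $\lambda_0$, polynomially many sites are necessary [13].

These algorithms assemble the tree from the leaves upward. Most phylogenies are instead computed by hill climbing on the likelihood, or by Markov chain Monte Carlo on the posterior. Maximizing the likelihood is NP-hard in the worst case [3, 15], and little has been proved about these searches on data drawn from the model.

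The closest earlier result is due to Roch and Sly [17]. For symmetric models with discretized edge lengths below the phase transition, they show that $O(\log n)$ sites make the true tree the *global* maximum of the likelihood. Their theorem does not address local maxima, and they leave open the removal of discretization. On a known topology with very short edges, Clancy, Lyu and Roch [4] analyze the optimization of real edge lengths from polynomially many sites.

For Markov chains, Mossel and Vigoda [14] prove mixing times exponential in $N$ when the data come from a mixture of two trees. For data from one tree, Štefankovič and Vigoda [19] prove rapid mixing under two strong conditions: the edges are so short that a site rarely carries more than one mutation in the whole tree, and $N$ is exponential in $n$.

We prove three results, all for edge lengths that do not shrink with $n$.

- With $O(\log n)$ sites, the likelihood has no incorrect local maximum with respect to the replacement of $r$ edges, where $r$ is independent of $n$. Local search therefore finds the true tree in polynomial time.
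- The nearest-neighbor interchange chain mixes in polynomial time when $N=\Theta(\log n)$. When coupled with one heated chain, it mixes in polynomial time for every larger $N$ as well.
- For short edges of comparable length, neither result needs discretization. In this range, maximum likelihood over a real interval of edge lengths needs only $O(\log n)$ sites.

For discretized CFN trees, both the sequence length and the threshold $\lambda_0$ are best possible. Appendix B extends the discretized results to all reversible models.

The main difficulty is overfitting. There are $e^{\Theta(n\log n)}$ trees and only $O(\log n)$ sites, so a repair that helps in expectation may fail on the observed data. We therefore do not rely on any one repair. A tree with $D$ errors has on the order of $D$ available repairs, and we show that the *sum* of their gains is large except with probability $e^{-cDN}$. There are only $n^{O(D)}$ such trees.

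From [17] we take the idea of grading a union bound by the number of errors, and of detecting errors through reconstructed ancestral states. The new step is a comparison of conditional distributions, which turns many weakly visible errors into one profitable move of bounded size.

## 2. Background on likelihood and tree rearrangements

A *tree* $S$ is an unrooted binary tree with leaf set $X$, $|X|=n\ge4$, and edge lengths $L_S(e)$. Put $\theta_e=e^{-2L_S(e)}$. The CFN model assigns spins $\sigma_v=\pm1$ to the vertices with probability

$$P_S(\sigma)=2^{-|V|}\prod_{e=vw}(1+\theta_e\sigma_v\sigma_w).\tag{1}$$

Equivalently, one spin is uniform and the edge variables $\zeta_e=\sigma_v\sigma_w$ are independent with means $\theta_e$. The spins on a connected subtree follow the CFN model on that subtree. For $Y\subset X$, the restriction $S|Y$ is obtained from the span of $Y$ by suppressing vertices of degree two and adding lengths. It induces the same law on $Y$ as $S$ does.

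A *character* is the vector of leaf spins. We observe independent characters $\chi_1,\dots,\chi_N$ from the true tree $T$. The log-likelihood of $S$ is

$$\ell(S)=\sum_{i=1}^N\log P_S(\chi_i).$$

All edges will have length at least a fixed $\delta>0$. Put $b=e^{-\delta}$ and $\kappa=(1+b)/(1-b)$. Any edge of length at least $\delta/2$ contributes a factor in $[1-b,1+b]$ to (1).

An *identification* of two trees is a bijection between their vertex sets that fixes $X$. Let $d(S,S')$ be the minimum, over identifications, of the number of edges of $S$ that do not occur in $S'$ with the same ends and the same length. This metric is a version of the blow-up distance of [17].

A subtree prune and regraft (SPR) move detaches a subtree and reattaches it on another edge. It replaces at most three edges. A nearest-neighbor interchange (NNI) swaps two subtrees across an internal edge.

**Lemma 2.1.**

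(a) *For every character $x$, $|\log P_S(x)-\log P_{S'}(x)|\le d(S,S')\log\kappa$.*

(b) *Suppose $X$ is partitioned into $j$ classes whose spans are vertex-disjoint in $S$ and in $S'$. Suppose the restrictions of $S$ and $S'$ to each class have the same topology, and differ in at most $i$ lengths altogether. Then $d(S,S')\le 11j+i$.*

(c) *If $d(S,S')\le r$, the two topologies are at most $2r$ SPR moves apart. If the topologies are equal, at most $10r$ lengths differ.*

**Proof of Lemma 2.1:** Part (a) follows from (1).

Contracting $j$ disjoint spans that cover $X$ leaves a tree with at most $2(j-1)$ edges, so at most that many edges lie outside the spans. In (b), the restrictions have at least $2n-3j$ edges in total. At most $4j$ of these are subdivided in $S$, and at most $4j$ in $S'$. Identifying corresponding branch vertices proves the bound.

In (c), the components of the common edges divide $X$ into at most $r+1$ classes, which form an agreement forest. By Allen and Steel [1], such a forest implies that $r$ bisection and reconnection moves suffice, and each of these is a product of at most two SPR moves. For all but $10r$ edges, the edge and all its neighbors lie in one span. Such an edge is determined by the same quartet or triple of taxa in both trees. If the topologies are equal, it therefore corresponds to itself and has the same length. □

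## 3. Background on learning ancestral characters

The phase transition enters only through the following standard estimate (see [7]). Put $\eta_0=2e^{-4g}-1$, which is positive exactly when $g<\lambda_0$.

**Lemma 3.1.** *Suppose all lengths are at most $g<\lambda_0$, and let $yy'$ be an edge. There is an odd $\pm1$-valued function $\hat\sigma$ of the leaves on the $y'$ side such that $\mathbb E[\sigma_y\hat\sigma]\ge\eta_0$.*

**Proof of Lemma 3.1:** If $y'$ is a leaf, put $Z=\sigma_{y'}/\theta_{yy'}$. Otherwise put $Z=(Z_1+Z_2)/(2\theta_{yy'})$, where $Z_1,Z_2$ are defined recursively for the other two edges at $y'$. Then $\mathbb E[Z\mid\sigma_y]=\sigma_y$ and $\mathbb E Z_1Z_2=1$. By induction,

$$\mathbb EZ^2\le e^{4g}(1+\eta_0^{-1})/2=\eta_0^{-1}.$$

Let $m$ be the conditional mean of $\sigma_y$ given these leaves. Since $\mathbb E[mZ]=1$, we have $\mathbb E|m|\ge\mathbb Em^2\ge\eta_0$. Take $\hat\sigma=\operatorname{sign}m$, breaking ties by the spin of a fixed leaf. □

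## 4. General outline and main results

Fix $0<\delta\le f\le g<\lambda_0$ and suppose the lengths of $T$ lie in $[f,g]$. A *candidate* is any tree whose lengths lie in a set $\Lambda$. We consider two settings.

**(A)** $\Lambda=\{\delta,2\delta,\dots,G\}$, and $T$ is a candidate.

**(B)** $\Lambda=[\delta,G]$, and $g^{5/4}\le c_0f$ for a small absolute constant $c_0$.

In both settings $G$ is any constant exceeding a value $G_0(\delta,f,g)$. Candidates may thus have edges far above the phase transition. Setting (B) allows any fixed ratio $g/f$ once $g$ is small enough. Constants $c,C>0$ may depend on the fixed parameters, but never on $n$, $N$, $T$ or the error probability $\xi$.

**Theorem 4.4** below concerns Markov chains. It rests on the following description of the likelihood.

**Theorem 4.1.** *In either setting there are constants $r,c,C$ such that, if $N\ge C\log(n/\xi)$, the following holds with probability at least $1-\xi$. For every candidate $S$ whose topology differs from that of $T$, there is a candidate $S'$ with*

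$$d(S,S')\le r\qquad\text{and}\qquad \ell(S')\ge\ell(S)+cN.$$

*In setting (A) this holds for every candidate $S\ne T$.*

Algorithm CLIMB starts from any candidate. As long as replacing at most $r$ edges can raise $\ell$ by $cN/2$, it makes such a replacement. In setting (B), new lengths come from a fixed finite net of $\Lambda$, fine enough that rounding $r$ lengths costs at most $cN/2$.

**Corollary 4.2.** *On the event of Theorem 4.1, every maximum likelihood candidate has the topology of $T$. From any start, CLIMB stops at that topology after $O(n)$ rounds and $Nn^{O(1)}$ operations.*

Indeed, $-CnN\le\ell\le0$ by (1), and each round inspects $n^{O(r)}$ trees.

For Bayesian inference, take the uniform prior on topologies and independent edge lengths with a fixed law $\mu$ whose support is $\Lambda$.

**Definition 4.3.** *The* topology chain *has topologies $t$ as states, with weights $W(t)=\int e^{\ell(t,L)}\prod_e d\mu(L(e))$. It proposes a uniformly random NNI.*

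*In setting (A), the* joint chain *has candidates as states, with weights $W(S)=e^{\ell(S)}\prod_e\mu(L_S(e))$. With equal probability it proposes a random NNI, keeping all lengths, or a uniformly random new length for a random edge.*

*At inverse temperature $\beta\in(0,1]$, either chain is the lazy Metropolis chain for $\pi_\beta\propto W^\beta$. Its* Metropolis-coupled version [8] *has stationary law $\pi_1\otimes\pi_\beta$. With equal probability it updates the first copy, updates the second, or makes a lazy Metropolis proposal to swap them.*

Thus $\pi_1$ is the posterior. The topology chain is the one studied in [14]. A step of the joint chain costs $O(nN)$ operations. Mixing times are measured from the worst initial state, to total variation distance $1/4$.

**Theorem 4.4.** *There is a constant $C$ such that, on the event of Theorem 4.1, the following hold for both chains whenever $\beta N\ge C\log n$.*

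(a) *$\pi_\beta$ gives the true state probability at least $1-1/n$.*

(b) *The mixing time is at most $n^Ce^{C\beta N}$.*

(c) *The Metropolis-coupled version has mixing time at most $Nn^Ce^{C\beta N}$.*

*In particular, the posterior chain mixes in time $n^{O(1)}$ when $C\log n\le N=O(\log n)$. With $\beta=C\log(n)/N$, the coupled chain mixes in time $Nn^{O(1)}$ for every $N\ge C\log n$.*

Both theorems are proved in Section 7. Section 6 divides $S$ and $T$ into common *units* and shows that a fixed fraction of the units reveal an error. A repair removes a block of at most $K$ units from $S$, assembles it as in $T$, and attaches it anywhere. The arbitrary attachment costs $O(1)$ per site on average. Section 5 shows that correct assembly gains an amount of order $K$ on average.

## 5. A conditional independence toolkit

A *division* of a tree is a partition of its vertices into $M$ connected sets, called *units*, each with at most three outgoing edges. Contracting the units gives a tree with $M$ nodes and degrees at most three. For a set $A$ of units, $x_A$ denotes the spins of the taxa they contain. A unit may contain many taxa or none. This section uses only the lower bound $\delta$ on lengths.

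By (1), for any event $\mathcal E$ determined by spins outside a unit $u$,

$$\kappa^{-3}\le P(x_u\mid\mathcal E)/P(x_u)\le\kappa^3.\tag{2}$$

For even $m$, the contracted tree can be split into connected parts of at most $m$ units by cutting at most $2M/m$ edges. To see this, root it at a leaf. While more than $m$ nodes remain, cut off a minimal rooted subtree with at least $m/2$ nodes.

We place an auxiliary spin at the midpoint of every cut edge. Given these spins, the parts are independent.

**Lemma 5.1.** *For every $\epsilon>0$ there is $m=m(\epsilon,\delta)$ with the following property. Every division has a partition into connected pieces $Q$ of at most $m$ units, and numbers $\iota(u)\ge0$ with $\sum_u\iota(u)\le\epsilon M$, such that*

$$\Big|\log P(x_A\mid x_O,\mathcal E)-\sum_Q\log P(x_{A\cap Q}\mid x_{O\cap Q})\Big|\le\iota(A):=\sum_{u\in A}\iota(u).\tag{3}$$

*Here $A,O$ are any disjoint sets of units, and $\mathcal E$ is any event determined by the midpoint spins. The pieces and $\iota$ depend only on the contracted tree.*

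**Proof of Lemma 5.1:** Use the partition above and condition on the vector $s$ of midpoint spins. An edge transforms a half log-likelihood ratio by the map $z\mapsto\operatorname{artanh}(\theta\tanh z)$. This map is $b$-Lipschitz and bounded by $\frac12\log\kappa$. Flipping one midpoint spin therefore changes the conditional log-odds of a spin $t$ edges further on by at most $2b^t\log\kappa$, whatever other spins are conditioned on.

The variable $x_u$ depends on the rest of the tree through at most three spins of $u$. Let $Q$ be its piece and $O'\subset Q\setminus\{u\}$. As $s$ varies, $\log P(x_u\mid x_{O'},s)$ varies by at most

$$\iota(u):=6\log\kappa\sum_{e\in\partial Q}b^{t(u,e)},$$

where $t(u,e)$ is the distance from $u$ to $e$ in the contracted tree. By the chain rule, $\log P(x_{A\cap Q}\mid x_{O\cap Q},s)$ varies by at most $\iota(A\cap Q)$. Since the pieces are independent given $s$, averaging over $s$ gives (3).

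For any $j$, each side of a cut edge contributes at most $2^j+mb^j$ to $\sum b^{t(u,e)}$. Hence

$$\sum_u\iota(u)\le24M\log\kappa\,(2^j/m+b^j).$$

Choose $j$ large, and then $m$. □

Now suppose $T$ and $S$ have divisions with the same units. Define the conditional divergence

$$\Delta(A)=\mathbb E_T\log\frac{P_T(x_A\mid x_{A^c})}{P_S(x_A\mid x_{A^c})}.$$

By the chain rule, $\Delta$ is nonnegative and increasing in $A$.

**Lemma 5.2.** *Suppose there are at least $\alpha M$ disjoint sets $A$, each of one or two units, for which the laws of $x_A$ under $T$ and $S$ are at total variation distance at least $\alpha$. Then there is $\gamma=\gamma(\alpha,\delta)>0$ such that every partition of the units into blocks $B$ satisfies*

$$\sum_B\Delta(B)\ge\gamma M.$$

**Proof of Lemma 5.2:** We first treat blocks consisting of single units. Apply Lemma 5.1 to both trees with $\epsilon=\alpha^2/16$, and let $\iota$ be the sum of the two error functions. At least $\alpha M/2$ of the given sets satisfy $\iota(A)\le\alpha/4$.

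For such a set, let $U$ be the union of the pieces of both partitions that meet $A$, so $|U|\le4m$. Apply (3) with $O=U^c$ and with $O=\emptyset$. Conditioning on $x_{U^c}$ moves the two laws of $x_A$ by at most $2\iota(A)$ in total, so they remain $\alpha/2$ apart. Pinsker's inequality gives $\Delta(U)\ge\alpha^2/2$.

We next use the perturbation argument of Holley and Stroock [9]. By (2), the law $P_S(x_U\mid x_{U^c})$ is within a factor $\kappa^{12m}$ of a product measure. Entropy is subadditive for product measures, and

$$\operatorname{Ent}_\nu(F)=\inf_{a>0}\int\big(F\log(F/a)-F+a\big)\,d\nu$$

has a nonnegative integrand. We may therefore pass to the product measure, apply subadditivity, and pass back. Taking for $F$ the ratio of the two conditional laws gives

$$\Delta(U)\le\kappa^{24m}\sum_{u\in U}\Delta(u).$$

Each unit lies in at most $2m$ of the sets $U$. Thus $\sum_u\Delta(u)\ge\gamma_1M$ for some $\gamma_1(\alpha,\delta)>0$.

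For general blocks, apply Lemma 5.1 to both trees again, now with $\epsilon=\gamma_1/8$. This gives a piece size $m'$ and a combined error function $\iota'$. Color the units with $2m'$ colors so that units sharing a piece in either tree have different colors.

Let $B'$ be the part of $B$ with a given color, and expand $\Delta(B')$ by the chain rule. In the term for $u$, all other units in both pieces of $u$ are conditioned on. So (3) gives

$$\Delta(B)\ge\Delta(B')\ge\sum_{u\in B'}\big(\Delta(u)-2\iota'(u)\big).$$

Averaging over colors and summing over blocks proves the lemma with $\gamma=\gamma_1/(4m')$. □

**Lemma 5.3.** *Let $F=\sum_jF_j$, where $F_j$ depends only on $x_{A_j}$ and $|F_j|\le a$. Suppose each unit lies in at most $a$ of the sets $A_j$. For every $\epsilon>0$ there is $c=c(a,\epsilon,\delta)>0$ such that*

$$\mathbb P\Big[\frac1N\sum_iF(\chi_i)\le\mathbb E_TF-\epsilon M\Big]\le e^{-cMN}.$$

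**Proof of Lemma 5.3:** Apply Lemma 5.1 to $T$ with error $\epsilon/(8a^2)$. Conditioning on the midpoint spins moves the law of $x_{A_j}$ by at most $2\iota(A_j)$ in total variation. It therefore moves the mean of $F$ by at most $\epsilon M/2$.

Given the midpoint spins at all sites, the pairs (piece, site) carry independent variables. Changing a piece $Q$ at one site changes $\sum_iF(\chi_i)$ by at most $2a^2|Q|$, and $\sum_Q|Q|^2\le mM$. The bounded differences inequality [11] gives the result with $c=\epsilon^2/(8a^4m)$. □

## 6. Locating the errors of a candidate

Fix a tolerance $0<\tau\le\min(\delta/2,1)$. Under an identification of $S$ with $T$, call an edge *matched* if it occurs in both trees with lengths differing by at most $\tau$. Let $D=D(S)$ be the least possible number of unmatched edges of $T$, and fix an identification attaining it.

A wrong topology has $D\ge1$. In setting (A), matched lengths are equal, so $D=d(S,T)$.

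**Lemma 6.1.** *There is $\alpha=\alpha(\delta,g,\tau)>0$ such that, whenever $D\ge1$, the trees $S$ and $T$ have a common division into $M>D$ units with the following properties.*

(a) *The division is determined by the unmatched edges. Its units are the single vertices of a set $V_0$ and the components of $T-V_0$. Each component is a* clade *or a* chain*, meaning that it is attached to $V_0$ by one or two edges respectively. Every edge with an end outside $V_0$ is matched.*

(b) *Let $S^*$ be obtained from $S$ by changing any lengths inside units, keeping them at least $\delta$. Then $T$ and $S^*$ satisfy the hypothesis of Lemma 5.2 with this $\alpha$.*

**Proof of Lemma 6.1:** An integer $h\ge3$ depending only on $\delta$ and $g$ will be chosen at the end. Put

$$s_0=-\tfrac12\log\eta_0,\qquad g_1=g+s_0+1,\qquad \rho=2(hg+s_0+1)+g_1,\qquad \epsilon=\tau/8,$$

and fix an integer $k_0>(\rho+1)/\delta$.

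*The division.* The construction follows the subtree and chain reductions of [1]. Since degrees agree, the unmatched edges have the same set of ends in $S$ as in $T$. Let $Z$ consist of these ends and the vertices of degree three in their span in $T$. Then $|Z|\le4D$, and each component of $T-Z$ has one or two attaching edges. When there are two, call the path between their inner ends the *spine*.

Let $V_0$ consist of $Z$ and all spines with at most $k_0$ vertices. Then (a) holds, the components of $S-V_0$ and $T-V_0$ coincide, and $D<M\le16(k_0+1)D$.

The *core* of either tree is the forest of edges that meet $V_0$. The two cores have the same leaves, which we call *probes*, and the same set $I=V_0\setminus X$ of vertices of degree three. Each unit contains at most two probes. A path of length at most $\rho+1$ between core vertices stays in the core, because it cannot traverse a chain.

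*Observable distances.* If a probe $y$ is a taxon, put $\hat\sigma_y=\sigma_y$. Otherwise some branch at $y$ lies entirely inside its unit and contains no other probe. Apply Lemma 3.1 in $T$ to this branch to define $\hat\sigma_y$.

By oddness, $\sigma_y\hat\sigma_y$ depends only on the edge variables of the branch. In both $T$ and $S^*$ we therefore have, for distinct probes,

$$|\mathbb E\,\hat\sigma_y\hat\sigma_z|=e^{-2\tilde d(y,z)},\qquad \tilde d(y,z)=\operatorname{dist}(y,z)+s_y+s_z,$$

where $s_y=-\frac12\log|\mathbb E\,\sigma_y\hat\sigma_y|\in[0,\infty]$. In $T$ we have $s_y\le s_0$. We regard $\tilde d$ as a tree metric by moving each probe to the end of a new pendant edge of length $s_y$. Write $\tilde d_T$ and $\tilde d_*$ for the two metrics.

Call a pair of probes *discrepant* if its two distances differ by more than $\epsilon$ and the smaller is at most $\rho$. The two laws on the units containing such a pair are at total variation distance at least $e^{-2\rho}(1-e^{-2\epsilon})/2$.

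Choose a maximal family of discrepant pairs such that no two pairs use the same unit, and let $p$ be its size. Call a probe *bad* if its unit is used. There are at most $4p$ bad probes, and no two other probes are discrepant. It remains to show that $p\ge cD$. We do so by constructing another identification.

*Most vertices are determined by nearby probes.* Call $v\in I$ *shallow* if, in each of its three directions in the core of $T$, there is a probe within $h$ edges.

Root each core component at a leaf. Let $n_j$ count the vertices of $I$ whose nearest descendant leaf is at least $j$ edges away. Every vertex of $I\setminus Z$ is adjacent to a probe, and every component meets $Z$, so $n_2\le8D$. Also $n_{j+1}\le n_j/2$. A vertex that is not shallow has a child or a sibling counted by $n_{h-1}$. Hence at most $2^{7-h}D$ vertices are not shallow.

For each shallow vertex choose three probes as in the definition, and call the vertex *good* if none of them is bad. A probe $y$ that is not bad is also called good, with the triple $(y,y,y)$. The number of core vertices that are not good satisfies

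$$n_{\rm bad}\le2^{7-h}D+2^{h+3}p.\tag{4}$$

For good $v$, let $\phi(v)$ be the median in $S^*$ of its triple. Then $\phi$ fixes the good probes. For good $v\in I$, the three probes are pairwise within $\rho+\epsilon$ in $S^*$. They are therefore leaves of one core component, and $\phi(v)\in I$. Moreover they lie within $hg+s_0+1$ of $\phi(v)$.

In a tree metric, the distance from a member of a triple to its median is half a signed sum of the three pairwise distances. For the medians $v,w$ of two triples,

$$\tilde d(v,w)=\max_{y,z}\big[\tilde d(y,z)-\tilde d(y,v)-\tilde d(z,w)\big],$$

where $y$ and $z$ range over the respective triples. By the choice of $\rho$, it follows that for good $v,w$,

$$\min\{\tilde d_T(v,w),\tilde d_*(\phi v,\phi w)\}\le g_1\ \Longrightarrow\ |\tilde d_T(v,w)-\tilde d_*(\phi v,\phi w)|\le4\epsilon.\tag{5}$$

Since $4\epsilon<\delta$, the map $\phi$ is injective.

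*The new identification.* Let $vw$ be a core edge of $T$ with good ends. By (5), the path from $\phi v$ to $\phi w$ has length at most $g_1$, so it lies in the core. It has no interior vertex of the form $\phi(z)$. Otherwise (5) would give

$$\tilde d_T(v,z)+\tilde d_T(z,w)\le\tilde d_T(v,w)+12\epsilon,$$

whereas the left side is at least $\tilde d_T(v,w)+2\delta$.

At most $n_{\rm bad}$ vertices of $I$ lie outside the image of $\phi$. Each lies on boundedly many of these paths, because $\phi$ is injective and the paths have at most $g_1/\delta$ edges. So all but $C_2n_{\rm bad}$ core edges of $T$ have good ends and are mapped to single edges, where $C_2$ depends only on $g_1/\delta$.

These edges are matched with their images in $S$, whose core lengths are those of $S^*$. If $v,w\in V_0$, this follows from (5). If $w\notin V_0$, then $v$ is its only neighbor in either core. Hence $\phi(v)=v$, and the edge was already matched.

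Extend $\phi$ to a permutation of $I$, and by the identity elsewhere. Edges outside the core stay matched. The minimality of $D$ gives $D\le C_2n_{\rm bad}$. Choose $h$ so that $C_22^{7-h}\le1/2$. Then (4) gives $p\ge cD$. □

## 7. Correctness and running time analysis

Take $\alpha$ from Lemma 6.1 and $\gamma$ from Lemma 5.2. Put $C_0=1+3\log\kappa$, and fix an even integer $K$ with

$$4(C_0+\log2)/K\le\gamma/4.\tag{6}$$

Choose $G_0\ge g$ so that $(\coth G_0)^{4K}\le e$.

Given a candidate $S$ with $D\ge1$, split its units into *blocks* of at most $K$ units, connected in $T$, by cutting at most $2M/K$ edges of $T$. If there is more than one block, there are at most $4M/K$. For a candidate $T'$ with the same edges as $T$, put

$$Y_B^{S,T'}(x)=\log P_{T'}(x_B)-\log P_S(x_B\mid x_{B^c}).$$

**Lemma 7.1.** *Suppose $T'$ and $S$ differ in at most $j$ lengths inside each unit. For each block $B$ there is a candidate $S_B$ with $d(S,S_B)\le r(K,j)$ and*

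$$\log P_{S_B}(x)-\log P_S(x)\ge Y_B^{S,T'}(x)-C_0\qquad\text{for all }x.$$

*If there is only one block, the term $C_0$ can be omitted.*

**Proof of Lemma 7.1:** If there is one block, take $S_B=T'$. If $B$ contains no taxa, take $S_B=S$. Otherwise the set $X_B$ of taxa in $B$ and its complement are both nonempty. Form the restrictions $S|(X\setminus X_B)$ and $T'|X_B$.

The taxa of a unit of $B$ all project to one edge or one vertex of the first restriction. So at most $K$ of its edges arise from suppressing vertices. In the second restriction there are at most $3K$ such edges, one for each edge leaving $B$. Shorten any edge longer than $G$ to length $G$. By the choice of $G_0$, this costs at most a factor $e$ in probability.

In each restriction, replace one edge by two edges of length $\delta$, and join the two new vertices by an edge of length $\delta$. A restriction consisting of one taxon is attached directly. This costs at most a factor $\kappa^3$. The resulting candidate satisfies

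$$P_{S_B}(x)\ge e^{-C_0}P_S(x_{B^c})P_{T'}(x_B),$$

which is the required inequality.

Deleting from $S$ the edges that leave units of $B$ divides $X$ into at most $3K+1$ classes. Lemma 2.1(b) applies to these classes in $S$ and $S_B$, with $i\le4K+2+jK$. This bounds $d(S,S_B)$. □

**Proof of Theorem 4.1 in setting (A):** Fix $S\ne T$ and write $Y_B=Y_B^{S,T}$. Its mean is $\Delta(B)$ minus the mutual information between $x_B$ and $x_{B^c}$ under $T$. That information is at most $\log2$ for each edge leaving $B$. Lemmas 6.1 and 5.2 give

$$\mathbb E_T\sum_BY_B\ge\gamma M-(4M/K)\log2.\tag{7}$$

Apply Lemma 5.1 to $S$ with $\epsilon=\gamma/8$, obtaining pieces $Q$ of size at most $m$. Define

$$\bar Y_B=\log P_T(x_B)-\sum_Q\log P_S(x_{B\cap Q}\mid x_{Q\setminus B}).$$

By (3), $\sum_B|Y_B-\bar Y_B|\le\gamma M/8$ for every character.

The function $\bar Y_B$ depends only on the union $A_B$ of the pieces meeting $B$. Each unit lies in at most $m$ of the sets $A_B$. Each unit also has the same marginal law in $S$ and $T$, so (2) gives $|\bar Y_B|\le6K\log\kappa$. We may thus apply Lemma 5.3 to $\sum_B\bar Y_B$ with $\epsilon=\gamma/4$. Except with probability $e^{-cMN}$,

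$$\frac1N\sum_i\sum_BY_B(\chi_i)\ge\mathbb E_T\sum_BY_B-\gamma M/2.\tag{8}$$

There are at most $(8n^3|\Lambda|)^D$ candidates at distance $D$ from $T$, and $M>D$. So for $N\ge C\log(n/\xi)$, with probability at least $1-\xi$, inequality (8) holds for all $S\neq T$. Combining (6), (7), (8) and Lemma 7.1 with $j=0$ gives

$$\sum_B\big(\ell(S_B)-\ell(S)\big)\ge\gamma MN/4.$$

There are at most $M$ blocks, so one of them gains at least $\gamma N/4$. □

In setting (B), a unit carries arbitrarily many real parameters, too many for a union bound. The next lemma shows that only those near the attaching edges matter.

For a clade or chain $u$, let $u^+$ be the binary tree formed by $u$ and its attaching edges. Let $\psi_u(s,x_u;L)$ be the probability, on $u^+$ with lengths $L$, that the taxa show $x_u$ and the outer ends of the attaching edges have spins $s$.

Measure distances between edges in the line graph, and let $t(e)$ be the distance from $e$ to the nearest attaching edge. Given an integer $R$, call an edge of some $u^+$ *far* if $t(e)>R$. All other edges are *near*. Let $\omega_u(x)$ be the oscillation of

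$$\log\psi_u(s,x_u;L^{\rm near},L_S^{\rm far})-\log\psi_u(s,x_u;L^{\rm near},L_T^{\rm far})\tag{9}$$

over all $s$ and both choices $L^{\rm near}\in\{L_S^{\rm near},L_T^{\rm near}\}$.

**Lemma 7.2.** *In setting (B), for sufficiently small $\tau$ there is a constant $C_1$ with the following property. For every $R$, if $N\ge C(R)\log(n/\xi)$, then with probability at least $1-\xi/2$ every candidate $S$ with $D\ge1$ satisfies one of the following.*

(i) *Changing one edge length raises $\ell(S)$ by at least $c(R)N$.*

(ii) *Every clade or chain $u$ satisfies $\frac1N\sum_i\omega_u(\chi_i)\le C_12^{-R}$.*

**Proof of Lemma 7.2:** See Appendix A. □

**Proof of Theorem 4.1 in setting (B):** Fix $\tau$ as in Lemma 7.2. This determines $\alpha,\gamma,K$ and $m$ as above, independently of $R$. We may assume that alternative (ii) holds. Let $S^*$ be $S$ with the far lengths of $T$, and let $T'$ be $T$ with the far lengths of $S$.

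Consider first the pair $(S^*,T)$. Inequality (7) holds by Lemma 6.1(b). The marginals of a unit in $S^*$ and $T$ differ in $O(2^R)$ lengths, so $\bar Y_B^{S^*,T}$ is bounded by a constant depending on $R$, and Lemma 5.3 applies.

The tree $S^*$ and its division are specified by one of at most $(8n^3)^D$ patterns of unmatched edges, together with $O(2^RM)$ near lengths. The sum $\sum_B\bar Y_B^{S^*,T}$ has a bounded derivative in each length. A net of $C(R)^M$ length vectors therefore approximates it to within $\gamma M/16$ for every character. Apply Lemma 5.3 with $\epsilon=\gamma/8$ to every pattern and net point. With probability at least $1-\xi/2$, inequality (8) then holds for all pairs $(S^*,T)$.

We now pass to the pair $(S,T')$. We have

$$\bar Y_B^{S,T'}=\log P_{T'}(x_B)-\sum_{Q\cap B\ne\emptyset}\big[\log P_S(x_Q)-\log P_S(x_{Q\setminus B})\big].$$

Each probability is a sum, over spins in $V_0$, of a product in which far lengths occur only in the factors $\psi_u$ of clades and chains in $B$ or $Q$.

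Change the far lengths from those of $T$ to those of $S$. The logarithm of an observed factor changes by a number $c_u(x)$, up to an error $\omega_u(x)$. The same $c_u(x)$ serves in all three terms, so these numbers cancel. An unobserved factor is constant for a clade. For a chain it is $(1+s_1s_2\prod\theta_e)/4$, with the product taken along the path between the outer ends, and its logarithm changes by $O(b^R)$. Consequently

$$\frac1N\sum_i\sum_B\big|\bar Y_B^{S,T'}(\chi_i)-\bar Y_B^{S^*,T}(\chi_i)\big|\le CmM(2^{-R}+b^R),$$

with $C$ independent of $R$. Choose $R$ so that this is at most $\gamma M/8$.

The bound (3) applies equally to $S$ and $S^*$. The calculation for setting (A), now using Lemma 7.1 with $j=O(2^R)$, gives a total gain of at least $\gamma MN/8$. Some block therefore gains $\gamma N/8$. □

**Proof of Theorem 4.4:** We use canonical paths [18] directed toward the mode, as Yang, Wainwright and Jordan [21] do for variable selection. Let $z_*$ be the true state.

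*An improving map.* We assign to each state $z\ne z_*$ a state $z^+$, obtained by replacing at most $r$ edges, such that

$$W(z^+)\ge e^{cN/4}W(z).\tag{10}$$

For the joint chain this follows from Theorem 4.1, since the prior changes by a bounded factor.

For the topology chain, partition $\Lambda$ into finitely many cells of positive $\mu$-measure. Take them so small that moving $r$ lengths within their cells changes $\ell$ by at most $cN/2$. A *recipe* lists at most $r$ edges to delete, the edges to insert, and a cell for each inserted edge. There are at most $n^C$ recipes.

On a wrong topology $z$, every length vector has a recipe that gains $cN/2$ for all choices of new lengths in its cells. So some recipe works on a set of length vectors contributing at least $n^{-C}W(z)$. Integrating over the new lengths shows that the resulting topology has weight at least $C^{-r}n^{-C}e^{cN/2}W(z)$. This gives (10).

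*Paths.* By Lemma 2.1(c), the topologies of $z$ and $z^+$ are at most $2r$ SPR moves apart. Perform each move by sliding the pruned subtree along the tree, one NNI at a time. This takes $O(n)$ steps, and every topology visited is within $2r$ SPR moves of the first.

For the joint chain, give each of these topologies the lengths it inherits from $z$ through those SPR moves. The resulting trees are within distance $6r$ of $z$. By Lemma 2.1(c), consecutive ones are joined by one NNI and $O(r)$ length changes, and the last is joined to $z^+$ by $O(r)$ length changes.

In both chains, every state on the path differs from $z$ in $O(r)$ edges. By Lemma 2.1(a), each transition on the path carries stationary flow at least $\pi_\beta(z)e^{-C\beta N}/(Cn)$. Moreover, some $A=n^{O(1)}$ bounds both the number of paths through a transition and the number of preimages of a state under $z\mapsto z^+$.

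*The spectral gap.* If $\beta N\ge C\log n$, then (10) gives $\pi_\beta(z^+)\ge2nA\,\pi_\beta(z)$. The states that reach a given $y$ in exactly $j$ applications of the map therefore have total mass at most $(2n)^{-j}\pi_\beta(y)$. Every state eventually reaches $z_*$, so (a) follows.

For any function $F$, apply Cauchy–Schwarz along each orbit with weights $2^{j+1}$. This gives

$$\operatorname{Var}F\le\sum_z\pi_\beta(z)\big(F(z)-F(z_*)\big)^2\le4\sum_{y\ne z_*}\pi_\beta(y)\big(F(y)-F(y^+)\big)^2.$$

Expanding each difference along its path bounds the right side by $n^Ce^{C\beta N}$ times the Dirichlet form of $F$. A lazy reversible chain has mixing time at most $\lceil\mathrm{gap}^{-1}\log(4/\pi_{\min})\rceil$ [10, Chapter 12]. Here $\log(1/\pi_{\min})=O(n\beta N)$, which proves (b).

For (c), map $(y,z)$ to $(y,z^+)$ when $z\ne z_*$. Map $(y,z_*)$ to $(z_*,y^+)$, by first swapping and then following the path of $y$ in the heated copy. The swap does not lower the stationary weight, since $z_*$ maximizes $W$. The same estimates apply with $2A$ in place of $A$, and now $\log(1/\pi_{\min})=O(nN)$. □

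## 8. Final remarks

The constant $r$ and the exponents in our running times are large, so CLIMB does not compete in speed with the algorithm of [12]. Theorem 4.1 does not exclude local maxima for single NNI or SPR moves. It shows that every such maximum has depth $O(N)$, regardless of the size of the tree. This depth is the source of the factor $e^{C\beta N}$ in Theorem 4.4, and explains why one heated chain is enough.

Two restrictions remain. Candidates must have lengths bounded below by $\delta$, which is used throughout Section 5. We also remove discretization only in setting (B), because Appendix A needs the influences of distant edges to be absolutely summable. We have not proved the result for real edge lengths all the way to $\lambda_0$.

## Appendix A. Real edge lengths

This appendix proves Lemma 7.2. Fix one of the $O(n^2)$ subtrees of $T$ that can occur as $u^+$. We regard all its leaves as observed, including the outer ends of the attaching edges, with their spins from the generating process.

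The *box* is the set of length vectors on $u^+$ within $\tau$ of the true ones. It contains the lengths of $S$ whenever $u$ is a unit for $S$. Write $J_e=\operatorname{artanh}\theta_e$, and let $\langle\cdot\rangle$ denote the posterior mean given the leaves. The *extended box* also lets $J_e$ on the attaching edges range over $[-\bar J,\bar J]$, where $\bar J=\operatorname{artanh}b$. Flipping an outer spin amounts to changing the sign of one of these couplings.

Differentiating (1) gives, for $e\ne e'$,

$$\partial_{\theta_e}\log\psi_u=\frac{\langle\zeta_e\rangle-\theta_e}{1-\theta_e^2},\qquad \partial_{\theta_e}\partial_{\theta_{e'}}\log\psi_u=\frac{\langle\zeta_e\zeta_{e'}\rangle-\langle\zeta_e\rangle\langle\zeta_{e'}\rangle}{(1-\theta_e^2)(1-\theta_{e'}^2)}.\tag{11}$$

We call the first expression the *score* of $e$.

**Lemma A.1.** *There is an absolute constant $C_3$ such that, for edges at distance $t\ge1$,*

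$$\mathbb E_T\sup_{\rm box}\big|\langle\zeta_e\zeta_{e'}\rangle-\langle\zeta_e\rangle\langle\zeta_{e'}\rangle\big|\le C_3\,g^{3/2}\,50^{-t}.$$

*The corresponding supremum $\Gamma_{ee'}$ over the extended box has mean at most $C\,50^{-t}$.*

**Proof of Lemma A.1:** We combine a Peierls estimate with the disagreement argument of van den Berg [20]. Since $g\le c_0^4$, we may assume $24\sqrt g\le10^{-4}$.

Draw a configuration from the posterior, and call a vertex *wrong* if its spin differs from the generating spin. Suppose a given set $V_1$ of $j\ge1$ internal vertices is entirely wrong. Let $A$ be the union of the wrong components that meet $V_1$. Flipping $A$ shows that a given set $A$ has posterior probability at most

$$\min\Big(1,\prod_{e\in\partial A}e^{-2J_e\zeta_e}\Big)\le\prod_{e\in\partial A}e^{-J_e\zeta_e},$$

where the $\zeta_e$ are the generating edge variables, which are independent.

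Lengths in the box are within a factor two of the truth, and $e^{-2J}=\tanh L$. Hence $\mathbb E\sup e^{-J_e\zeta_e}\le3\sqrt g$. There are at most $8^a$ possible sets $A$ of size $a$, since exploring from $V_1$ tests at most $3a$ vertices. Each has at least $a+2$ boundary edges. So the expected supremum of the probability that $V_1$ is wrong is at most

$$\sum_{a\ge j}8^a(3\sqrt g)^{a+2}\le18g\,(24\sqrt g)^j.$$

Now draw two independent posterior configurations. The covariance is half the mean product of their differences in $\zeta_e$ and in $\zeta_{e'}$. Suppose they agree at one of the $t$ vertices of the path joining $e$ to $e'$. Exchanging them beyond the first such vertex preserves their joint probability and reverses the sign of the product.

The covariance is therefore bounded in absolute value by twice the probability that they disagree at all $t$ vertices. In that case one of them is wrong at $\lceil t/2\rceil$ of these vertices. The expected supremum is thus at most $72g\,2^t(24\sqrt g)^{\lceil t/2\rceil}$, which proves the first claim. In the extended box, at most two of the factors $3\sqrt g$ are replaced by $e^{\bar J}$. □

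**Proof of Lemma 7.2:** Unless marked otherwise, constants do not depend on $R$. Put $\Gamma_{ee}=1$ and

$$A_{e,t}=\min\Big(1,\sum_{e':\,\operatorname{dist}(e,e')\ge t}\Gamma_{ee'}\Big).$$

At most $2^{j+1}$ edges are at distance $j$ from $e$, so $\mathbb EA_{e,t}\le C4^{-t}$. The derivative of $\langle\zeta_e\rangle$ in $J_{e'}$ is the covariance in Lemma A.1. Hence changing couplings at distance at least $t$ from $e$, within the extended box, changes $\langle\zeta_e\rangle$ by at most $CA_{e,t}$.

*The expected scores.* Let $\Phi_e(\theta)$ be the mean under $T$ of the score of $e$ at $\theta$, and let $H_{ee'}=\partial_{\theta_{e'}}\Phi_e$. All $\Phi_e$ vanish at the truth. Since $\psi_u$ is affine in $\theta_e$, the quantity $-H_{ee}$ is the mean square of the score.

Estimate the two end spins of $e$ from their own sides using Lemma 3.1, or directly at a leaf. The product of the estimates has mean $a\theta_e$ with $a\ge\eta_0^2$, and variance at most $36g$. The Cramér–Rao inequality gives $-H_{ee}\ge1/(40g)$ at the truth. Scores are bounded, and by Lemma A.1 they change by $O(\tau)$ in mean across the box. So for small $\tau$, throughout the box,

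$$-H_{ee}\ge\frac1{80g},\qquad |H_{ee'}|\le\frac{50^{-\operatorname{dist}(e,e')}}{80g}\quad(e'\ne e).\tag{12}$$

For the second bound, (11) and Lemma A.1 give an absolute constant times $g^{3/2}f^{-2}50^{-\operatorname{dist}(e,e')}$, and we use $g^{5/2}\le c_0^2f^2$.

*The event.* By Hoeffding's inequality, for $N\ge C(R)\log(n/\xi)$ the following hold with probability at least $1-\xi/2$, for all $u^+$ and all $e$.

1. For each $t\le R$, the sample mean of $A_{e,t}$ is at most $C4^{-t}$.
2. The sample mean of the score of $e$ is within $C4^{-R}$ of $\Phi_e$, uniformly on the box.

For the second statement, set all lengths at distance at least $R$ from $e$ to their true values. The resulting error is controlled by $A_{e,R}$. Then use a finite net for the remaining $O(2^R)$ lengths.

*Errors decay away from the attaching edges.* Let $u$ be a unit for $S$. Put $\epsilon_e=|\theta_e^S-\theta_e^T|$ and $w_e=4^{-\min(t(e),R)}$.

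Suppose that some edge has $\epsilon_e\ge4^{-R}$, and that the derivative of $\ell(S)/N$ toward $\theta_e^T$ is at least $4^{-R}$. The second derivative is bounded, so a short step in that direction gives alternative (i). Assume from now on that there is no such edge.

The score of $e$ in the whole tree $S$ is an average, over the outer spins $s$, of scores in $u^+$. It is therefore within $CA_{e,t(e)}$ of the score with the generating outer spins. By statements 1 and 2, its sample mean is within $Cw_e$ of $\Phi_e(\theta^S)$. Integrating (12) along the segment from $\theta^T$ to $\theta^S$ gives, for every edge of $u^+$,

$$\epsilon_e\le Cw_e+\sum_{e'\ne e}50^{-\operatorname{dist}(e,e')}\epsilon_{e'}.$$

We have $w_{e'}\le4^{\operatorname{dist}(e,e')}w_e$ and $\sum_{j\ge1}2^{j+1}(4/50)^j<1/2$. Considering an edge that maximizes $\epsilon_e/w_e$ shows that $\epsilon_e\le2Cw_e$ for all $e$. In particular, within $u^+$,

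$$\sum_{e\text{ near}}\epsilon_e\le C,\qquad \max_{e\text{ far}}\epsilon_e\le C4^{-R}.\tag{13}$$

*The oscillation.* Any two choices of $(s,L^{\rm near})$ in (9) are joined by a segment in the extended box. Along it, the attaching couplings change by $O(1)$ and every other near coupling changes by $O(\epsilon_e)$.

The derivative of (9) in a near coupling $J_e$ is the change in $\langle\zeta_e\rangle$ caused by switching the far lengths. By (13), far edges within distance $R$ of $e$ contribute at most $C2^R4^{-R}$ to this change. The others contribute at most $CA_{e,R}$. Now take sample means, and sum over near edges using statement 1 and (13). This gives alternative (ii). □

## Appendix B. Other reversible models of evolution

Consider an irreducible reversible rate matrix $\mathcal Q$ on $q$ states, with stationary law $p$. Scale it to have spectral gap $2$, so that its Kesten–Stigum bound is again $\lambda_0$.

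**Theorem B.1.** *In setting (A), Theorem 4.1, Corollary 4.2 and Theorem 4.4 hold for this model and its likelihood, with constants depending also on $\mathcal Q$.*

**Proof of Theorem B.1:** The proofs use three properties of the CFN model.

*Bounded edge factors.* Formula (1) becomes

$$P_S(\sigma)=\prod_vp(\sigma_v)\prod_{e=vw}k_{L(e)}(\sigma_v,\sigma_w),\qquad k_t(i,j)=e^{t\mathcal Q}(i,j)/p(j).$$

For $t\ge\delta/2$, the values of $k_t$ lie in a compact subinterval of $(0,\infty)$ containing $1$. Let $\kappa$ be the ratio of its endpoints. Since $k_t\to1$ as $t\to\infty$, we can choose $G_0$ so that shortening $4K$ edges to length $G\ge G_0$ costs at most a factor $e$. In (6) and (7), replace $\log2$ by $\log q$.

*Decay along a path.* By Birkhoff's theorem [2], a positive matrix whose entries are within a factor $\kappa$ of each other contracts Hilbert's projective metric by the factor $b=(\kappa-1)/(\kappa+1)$. Multiplication by a positive message from a side branch preserves this metric. This gives the bound $2b^t\log\kappa$ used in Lemma 5.1.

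*Observable distances.* Let $\nu$ be an eigenvector of $\mathcal Q$ with eigenvalue $-2$, normalized by $\sum_ip(i)\nu(i)^2=1$. Run the recursion of Lemma 3.1 from the leaf values $\nu(\sigma_a)$. It gives each probe a statistic $Z_y$ with $\mathbb E[Z_y\mid\sigma_y]=\nu(\sigma_y)$ and $\mathbb EZ_y^2\le\eta_0^{-1}$.

In setting (A) we need Lemma 6.1 only for $S^*=S$, where the units are identical in the two trees. In both trees, therefore,

$$\mathbb EZ_yZ_z=e^{-2\operatorname{dist}(y,z)},\qquad \mathbb E(Z_yZ_z)^2\le V:=\eta_0^{-2}/\min_ip(i).$$

By Cauchy–Schwarz, a difference $a$ between the two means forces total variation distance at least $a^2/(4V)$. The proof of Lemma 6.1 now applies with every $s_y=0$. The remaining arguments are unchanged. □
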